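\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\pa}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Xb}{\overline{X}}
\newcommand{\gt}{\widetilde{g}}
\newcommand{\at}{\widetilde{a}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\Dt}{\widetilde{\Delta}}
\newcommand{\nt}{\widetilde{\nabla}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
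\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Holographic Formulae for Determinants]{Holographic Formulae for
Determinants and Conformal Anomalies of GJMS Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{intro}

In even dimensions the determinant of a GJMS operator is not conformally
invariant. Its variation, the conformal anomaly, is a heat coefficient whose
order equals the dimension, and for general metrics it has been computed only
in low dimensions. In \cite{DD}, \cite{D}, \cite{BD}, D\'iaz, Dorn and Bugini
predicted from the AdS/CFT correspondence that the determinant and the anomaly
can both be read off from the scalar Laplacian of a Poincar\'e metric. We
prove these predictions in every even dimension. Our starting point is the
conjugation by which Fefferman and Graham \cite{FG3} derived Juhl's formulae
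\cite{J}.

Let $(M,g)$ be a closed Riemannian manifold of dimension $n=2m$. An even
asymptotically hyperbolic metric on the interior $X$ of a compact manifold
$\Xb$ with boundary $M$ is a metric which near $M$ has the form
$$
g_+=r^{-2}\left(dr^2+h_r\right),
$$
where $h_r$ is smooth in $r^2$ and $h_0=g$. Smoothness on $\Xb$ will always
mean smoothness in $r^2$, and we extend $r$ to a positive function on $X$.
Replacing $g$ by a conformal metric changes $r$ and $h_r$ but not $g_+$. We
call $g_+$ a Poincar\'e metric if $\Ric(g_+)+ng_+=O(r^{n-2})$ and the
coefficient of $r^{n-2}$ has vanishing tangential trace.

In the variables $t=\sigma/r$, $\rho=-r^2/2$, the Lorentzian cone over $g_+$ is
\begin{equation}\label{amb}
\gt=-d\sigma^2+\sigma^2g_+=2\rho\,dt^2+2t\,dt\,d\rho+t^2h_r,
\end{equation}
and it extends smoothly across $\rho=0$. For a Poincar\'e metric this is the
ambient metric of \cite{FG2}. All our Laplacians have the sign of
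$\sum\pa_i^2$. Let $\at_j$ be the $j$-th heat invariant of the scalar
Laplacian, evaluated on $\gt$. Thus $\at_0=1$, $\at_1$ is one sixth of the
scalar curvature, and $\at_2=|\widetilde{\rm Rm}|^2/180$ modulo Ricci terms.
For a Poincar\'e metric,
$$
I_j=\Dt^{m-j}\at_j\big|_{\rho=0,t=1},\qquad 1\leq j\leq m,
$$
is a pointwise conformal invariant of $g$ of weight $-n$. One has $I_1=0$,
since the scalar curvature of an ambient metric is $O(\rho^m)$.

The constants in our formulae come from the polynomials
$$
\beta_l(\nu)=\frac1{(2l)!}\int_0^\nu\prod_{i=0}^{l-1}(i^2-\lambda^2)\,d\lambda,
\qquad l\geq0 .
$$
Set
\begin{equation}\label{cW}
c_\nu=\frac{2(-1)^m\beta_m(\nu)}{(4\pi)^m(m-1)!},\qquad
\cW_\nu=\sum_{j=2}^m\frac{(j-1)!\,\beta_{m-j}(\nu)}{(4\pi)^m(m-1)!}\,I_j .
\end{equation}

Let $P_{2k}=(-\Delta)^k+\ldots$, $1\leq k\leq m$, be the operators of
\cite{GJMS}. Let $Q$ be the critical $Q$-curvature, so that
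$e^{n\omega}\widehat Q=Q+P_n\omega$ if $\widehat g=e^{2\omega}g$. The anomaly
$a(P_{2k})$ is the coefficient of $\tau^0$ in the small time expansion of the
kernel of $e^{-\tau P_{2k}}$ on the diagonal. For a functional $\mathcal F$ of
$g$, define $\grad\mathcal F$ by
$\pa_\epsilon\mathcal F(e^{2\epsilon\omega}g)|_{\epsilon=0}
=\int_M\omega\,\grad\mathcal F\,dv_g$.

\begin{theorem}\label{anomaly}{\bf Anomaly formula.}
Let $n\geq4$ be even and $1\leq k\leq n/2$. There is a Riemannian invariant
$F_k$ of weight $-n$, polynomial in $k$, such that for every metric
\begin{equation}\label{anomform}
k\,a(P_{2k})=c_kQ+\cW_k+\grad\int_MF_k\,dv_g .
\end{equation}
In particular $k\int a(P_{2k})\,dv_g=\int(c_kQ+\cW_k)\,dv_g$.
\end{theorem}

For a self-adjoint elliptic operator $P$ with $N$ negative eigenvalues, put
$\det'P=(-1)^Ne^{-\zeta'(0)}$, where $\zeta(z)=\sum|\lambda|^{-z}$ is summed
over the nonzero eigenvalues. Put $\det P=\det'P$ if $P$ is invertible and
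$\det P=0$ otherwise.

\begin{theorem}\label{polyakov}{\bf Polyakov formula.}
Let $n$, $k$, $F_k$ be as above, and let $\{\phi_i\}$ be an orthonormal basis
of $\ker P_{2k}$. If $\widehat g=e^{2\omega}g$, then
\[
\begin{split}
\log\frac{\det'\widehat P_{2k}}{\det'P_{2k}}
={}&-c_k\int_M(\omega P_n\omega+2Q\omega)\,dv_g-2\int_M\omega\,\cW_k\,dv_g\\
&-2\int_M\big(\widehat F_k\,dv_{\widehat g}-F_k\,dv_g\big)
+\log\det\Big(\int_Me^{2k\omega}\phi_i\phi_j\,dv_g\Big).
\end{split}
\]
\end{theorem}

Write $\equiv$ for equality modulo gradients of integrals of Riemannian
invariants of weight $-n$. For $n=4$ and $n=6$, \eqref{anomform} reads
\begin{align*}
(4\pi)^2k\,a(P_{2k})&\equiv\Big(\frac{k^5}{60}-\frac{k^3}{36}\Big)Q
+\frac{k}{180}|W|^2,\\
(4\pi)^3k\,a(P_{2k})&\equiv\frac{3k^7-21k^5+28k^3}{15120}\,Q
-\frac{k^3}{12}I_2+kI_3 .
\end{align*}
In dimension 4 the anomalies were found by Branson and \O rsted \cite{BO} and
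Branson \cite{Br2}. For dimension 6 see \cite{Br1}, \cite{BFT}, \cite{BT}.
Bugini and D\'iaz \cite{BD} checked the holographic prediction in these two
dimensions. In general dimension the constant $c_k$, which can be computed on
the round sphere, was known from the work of D\'iaz \cite{D} and Dowker
\cite{Do}.

Branson \cite{Br3} conjectured that Polyakov formulae of the above shape hold
in all even dimensions. Alexakis' theorem \cite{A} shows that an anomaly is a
multiple of $Q$ plus some conformal invariant, modulo a divergence. Boulanger
\cite{Bo} has given a BRST argument that the divergence can be taken to be a
gradient; see the discussion in \cite{CG}. Neither identifies the conformal
invariant, and we use neither. Theorem~\ref{anomaly} identifies it for all $n$
and $k$.

Theorems~\ref{anomaly} and \ref{polyakov} follow from a global formula which
does not need the Einstein condition. Let
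$R_\nu=(-\Delta_+-m^2+\nu^2)^{-1}$ be the resolvent of $g_+$, continued
meromorphically from $\operatorname{Re}\nu>0$, and let $S_\nu$ be the
scattering operator. The fractional GJMS operator
$$
P_{2\nu}=4^\nu\frac{\Gamma(\nu)}{\Gamma(-\nu)}S_\nu
$$
has principal symbol $|\xi|^{2\nu}$. For a Poincar\'e metric it equals the
GJMS operator at $\nu=k$, provided that $m^2-k^2$ is not an eigenvalue of
$-\Delta_+$ \cite{GZ}. The kernel of $R_\nu-R_{-\nu}$ is smooth, and we set
$$
\Pi_\nu(x)=2\nu\,(R_\nu-R_{-\nu})(x,x).
$$
For a function $f$ on $X$ with an expansion in powers of $r$, define $L(f)$
and the renormalized integral $\fp(f)$ by meromorphic continuation:
$$
\int_Xr^zf\,dv_+=\frac{L(f)}z+\fp(f)+O(z).
$$
The number $L(f)$ is independent of the choice of $r$, and $V=\fp(1)$ is the
renormalized volume. Finally let
$\kappa(\nu)=\frac12\pa_\nu\log\big(4^\nu\Gamma(\nu)/\Gamma(-\nu)\big)$.

By a local invariant we mean a function on $M$ given in every chart by the same
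polynomial in $g^{-1}$ and the derivatives of $h_r$ at $r=0$, with $n$
derivatives in each monomial. By Weyl's invariant theory, $\pa_r^nh_r$ can
enter only through its trace. For a Poincar\'e metric this trace and the lower
Taylor coefficients are determined by $g$ \cite{FG2}. A local invariant is
then a Riemannian invariant of $g$ of weight $-n$.

\begin{theorem}\label{global}{\bf Determinant formula.}
Let $n\geq2$ be even. There is a local invariant $\ell_\nu$, polynomial in
$\nu$, with the following property. For every even asymptotically hyperbolic
metric, $\det P_{2\nu}$ extends meromorphically to a neighborhood of
$[0,\infty)$, takes the value $\pm1$ at $\nu=0$, and satisfies
\begin{equation}\label{detform}
\pa_\nu\log\det P_{2\nu}
=-\fp(\Pi_\nu)+\kappa(\nu)L(\Pi_\nu)+\int_M\ell_\nu\,dv_g
\end{equation}
for all $\nu>0$ outside a discrete set.
\end{theorem}

Formally $-\fp(\Pi_\nu)$ is the logarithmic derivative of
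$\det R_\nu/\det R_{-\nu}$. So Theorem~\ref{global} is the identity proposed in
\cite{DD}, with the local counterterms which it requires. For $n$ odd there is
no anomaly, and the corresponding result is due to Guillarmou \cite{G3}, who
deduced a formula for determinants on Kleinian manifolds. The even-dimensional
counterpart is the following.

\begin{theorem}\label{klein}{\bf Formula for Kleinian manifolds.}
Let $X$ be an oriented convex cocompact hyperbolic manifold of dimension
$2m+1$, with Selberg zeta function $\cZ$. Let $1\leq k<m$, and suppose that
$m^2-k^2$ is not an eigenvalue of $-\Delta_+$. Then
$$
\det P_{2k}=\pm\frac{\cZ(m-k)}{\cZ(m+k)}
\exp\Big(-\frac{2\,m!}{\pi^m}\beta_m(k)V+\int_MG_k\,dv_g\Big),
$$
where $G_k$ is a Riemannian invariant of weight $-n$ depending only on $n$ and
$k$.
\end{theorem}

The proofs produce $\ell_\nu$, $F_k$ and $G_k$ by a finite symbol calculation,
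but we do not give them in closed form. Theorem~\ref{global} does not cover
metrics with logarithmic terms. This places no restriction on $g$ in
Theorems~\ref{anomaly} and \ref{polyakov}, because the Einstein condition is
imposed only to finite order.

The idea taken from \cite{FG3} is to conjugate by the square root of the
volume density. Set $w=(\det h_r/\det g)^{1/4}$, and let $\delta$ be the
divergence of $g$. Restricted to $X$, the main identity of that paper says
\begin{equation}\label{key}
(\Delta_++m^2-\nu^2)(r^mw^{-1}\psi)=r^mw^{-1}\cL_\nu\psi,\qquad
\cL_\nu=(r\pa_r)^2-\nu^2+r^2\cM(r),
\end{equation}
where
$$
\cM(r)=\delta(h_r^{-1}d)
-w^{-1}\big[\pa_r^2-(n-1)r^{-1}\pa_r+\delta(h_r^{-1}d)\big]w
$$
is Juhl's family of second order operators. The geometry enters only through
$\cM(r)$, which is self-adjoint for the fixed measure $dv_g$ and does not
involve $\nu$. Fefferman and Graham used this at integer weights, one at a
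time. Here we let the weight vary.

A Laplace transform turns $\cL_\nu\psi=0$ into a heat equation whose
coefficients are polynomial in $\nu$. In \S\ref{symbols} this gives an
extension of Juhl's formula to the full symbol of $P_{2\nu}$, which joins
$P_{2k}$ to the identity. In \S\ref{traces} we differentiate along this
family. The Wronskian of $\cL_\nu$ shows that the two sides of
\eqref{detform} are regularizations of the trace of the same operator, and
their difference is a residue. The dependence on $\nu$ can also be separated
from the geometry in the resolvent kernel. We do this in \S\ref{ambient}, where
the $\at_j$ and $\beta_l$ appear. In \S\ref{anomalies} we take the conformal
variation of \eqref{detform} and integrate from $\nu=0$ to $\nu=k$.

\section{Symbol Formulae}\label{symbols}

In this section we compute the symbols of the Poisson and scattering operators
from \eqref{key}. That identity needs no Einstein condition. Indeed, with
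$\varpi=r^{-m}w$ one has
$$
dv_+=\varpi^2\,\frac{dr}{r}\,dv_g,\qquad
\Delta_+=\varpi^{-2}\circ r\pa_r\circ\varpi^2\circ r\pa_r+r^2\Delta_{h_r}.
$$
Conjugation by $\varpi$ turns the first term of $\Delta_+$ into
$(r\pa_r)^2-\varpi^{-1}\big((r\pa_r)^2\varpi\big)$, and it turns
$\Delta_{h_r}$ into $\delta(h_r^{-1}d)-w^{-1}\delta(h_r^{-1}dw)$. This gives
\eqref{key}.

We use the following results from scattering theory.

\begin{enumerate}
\item[(a)] $R_\nu$ is meromorphic in $\C$ \cite{MM}, \cite{G1}. The operator
$r^{-m-\nu}R_\nu r^{m+\nu+2}$ is meromorphic on $C^\infty(\Xb)$. For bounded
$\nu$ and large $N$ it is also meromorphic from $H^N(\Xb)$ to $H^{N+1}(\Xb)$
\cite{V}. We fix a discrete set $\cE=-\cE\subset\C$ which contains
$\frac12\Z$ and all the poles.

\item[(b)] Let $\operatorname{Re}\nu>0$, $\nu\notin\cE$, and
$f\in C^\infty(M)$. There is a unique solution
$\cP_\nu f=r^{m-\nu}F+r^{m+\nu}G$ of $(\Delta_++m^2-\nu^2)u=0$ with $F,G$
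smooth and $F|_M=f$. By definition $S_\nu f=G|_M$. Both operators continue
meromorphically. One has $S_\nu^t=S_\nu$ and $S_\nu S_{-\nu}=1$, and $S_\nu$ is
unitary for imaginary $\nu$. Under a conformal change,
$\widehat P_{2\nu}=e^{-(m+\nu)\omega}P_{2\nu}e^{(m-\nu)\omega}$ \cite{GZ}.

\item[(c)] $(1-\Delta)^{-\nu/2}P_{2\nu}(1-\Delta)^{-\nu/2}$ is a meromorphic
family of bounded operators with poles of finite rank. Moreover
$2\nu(R_\nu-R_{-\nu})=\cP_\nu S_\nu^{-1}\cP_\nu^t$ \cite{G1}, \cite{G2}.
\end{enumerate}

Put $\mu=r^2/4$ and write the Taylor series of $\cM$ as
$\sum_{i\geq0}\cM_i\mu^i$. Work in a chart $y$ on $M$, with $|\xi|$ the
$g$-norm. A heat symbol is a function $h=p(\tau,y,\xi)e^{-\tau|\xi|^2}$ with
$p$ polynomial in $(\tau,\xi)$. We give $\xi$ degree $1$, and $\tau$ and $\mu$
degree $-2$. For $\xi\neq0$ define
$$
\cB h=\frac{4^{-\nu}r^\nu}{\Gamma(\nu)}
\int_0^\infty\tau^{-\nu-1}e^{-\mu/\tau}h\,d\tau .
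$$
Integration by parts gives
\begin{equation}\label{intertwine}
\big[(r\pa_r)^2-\nu^2\big]\cB h=-r^2\cB(\pa_\tau h),\qquad
\mu\,\cB h=\cB(Dh),
\end{equation}
where $D=\tau(\nu-1-\tau\pa_\tau)$. So the equation $\cL_\nu\cB H=0$ leads to
the formal problem
\begin{equation}\label{heat}
\pa_\tau H=\sum_{i\geq0}\cM_iD^iH,\qquad H|_{\tau=0}=1,
\end{equation}
in which $\cM_i$ acts on symbols as $e^{-iy\cdot\xi}\cM_ie^{iy\cdot\xi}$. When
$\cM$ is constant, $\cB H$ is the extension formula of Stinga and Torrea
\cite{ST}.

Equation \eqref{heat} has a unique solution $H=\sum_{j\geq0}h_j$ with $h_j$ a
heat symbol of degree $-j$. In fact $h_0=e^{-\tau|\xi|^2}$. For $j\geq1$ the
equation prescribes $(\pa_\tau+|\xi|^2)h_j$ in terms of $h_0,\ldots,h_{j-1}$,
and $h_j$ vanishes at $\tau=0$. Write
$$
h_j=\sum_lh_{j,l}(y,\xi)\,\tau^le^{-\tau|\xi|^2},\qquad
k_l=\cB\big(\tau^le^{-\tau|\xi|^2}\big).
$$
The $h_{j,l}$ are polynomials in $\nu$, $\xi$, $g^{-1}$ and the derivatives of
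$h_r$ at $r=0$, with $j$ derivatives in each monomial. Also $h_{j,0}=0$ for
$j\geq1$.

Let $\cS^a$ denote the families $F(\mu)$, $0\leq\mu\leq\mu_0$, of
pseudodifferential operators on $M$ with the following properties. Their
kernels are smooth in $(\mu,y,y')$ for $y\neq y'$. Their symbols satisfy
$$
|\mu^i\pa_\mu^{i'}\pa_y^\alpha\pa_\xi^\beta f|
\leq C\langle\xi\rangle^{\operatorname{Re}a-|\beta|-2i+2i'}
$$
for all indices, and have expansions in terms homogeneous of degrees $a-j$. The
usual symbol calculus gives asymptotic summation, invariance under
transposition, and $\cS^a\cS^b\subset\cS^{a+b}$. Note that $\cL_\nu$ maps
$r^{\pm\nu}\cS^a$ to $r^{2\pm\nu}\cS^{a+2}$.

\begin{proposition}\label{poisson}
Let $\nu\notin\cE$. The kernel of $\cP_\nu$ is smooth on $X\times M$. Near $M$
one has $\cP_\nu=r^mw^{-1}E$, where $E\in r^{-\nu}\cS^0+r^\nu\cS^{2\nu}$ has
symbol $\sum h_{j,l}k_l$ and is holomorphic in $\nu$. The full symbol of
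$P_{2\nu}$ is $\sum_{j\geq0}p_j$, where
\begin{equation}\label{fracjuhl}
p_j=\sum_l(-\nu)_l\,h_{j,l}\,|\xi|^{2\nu-2l}
\end{equation}
and $(x)_l=x(x+1)\cdots(x+l-1)$.
\end{proposition}

\begin{proof}
The function $k_l$ is a constant multiple of
$r^l|\xi|^{\nu-l}K_{\nu-l}(r|\xi|)$. The expansions of the Bessel function at
$0$ and $\infty$ allow us to write
$$
k_l=r^{-\nu}|\xi|^{-2l}\varphi^-_l(\mu|\xi|^2)
+r^{\nu}|\xi|^{2\nu-2l}\varphi^+_l(\mu|\xi|^2)
$$
with $\varphi_l^\pm$ Schwartz functions on $[0,\infty)$. From the defining
integral,
\begin{equation}\label{values}
\varphi_l^-(0)=\delta_{l0},\qquad
\varphi_l^+(0)=4^{-\nu}\Gamma(l-\nu)/\Gamma(\nu).
\end{equation}
Sum the series $\sum h_{j,l}k_l$ asymptotically, holomorphically in $\nu$, and
patch by a partition of unity in the variable $y'$. We obtain
$E'\in r^{-\nu}\cS^0+r^\nu\cS^{2\nu}$. After a smoothing correction, the
leading coefficient of its $r^{-\nu}$ part is the identity.

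By \eqref{intertwine} and \eqref{heat}, $\cL_\nu E'$ lies in
$r^{2-\nu}\cS^{-N}+r^{2+\nu}\cS^{2\nu-N}$ for every $N$. Its kernel is
therefore in $r^{2-\nu}C^\infty+r^{2+\nu}C^\infty$. Since $\nu\notin\Z$, the
first part can be removed to infinite order by adding to $E'$ a kernel in
$r^{2-\nu}C^\infty$. Multiply by $r^mw^{-1}$ and cut off away from $M$. The
remaining error is in $r^{m+\nu+2}C^\infty(\Xb\times M)$, and by (a) it is
removed by adding a kernel in $r^{m+\nu}C^\infty(\Xb\times M)$.

The result is $\cP_\nu$, by uniqueness if $\operatorname{Re}\nu>0$ and by
continuation otherwise. The partition of unity may be chosen to have a single
term near any given point, so the symbol is as stated in every chart. Finally,
\eqref{fracjuhl} follows from \eqref{values}.
\end{proof}

\begin{lemma}\label{integer}
For a Poincar\'e metric and $\nu=k\in\{1,\ldots,m\}$, the series
\eqref{fracjuhl} is the symbol of the GJMS operator $P_{2k}$.
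\end{lemma}

\begin{proof}
We have
$(-k)_l|\xi|^{2k-2l}=(-\pa_\tau)^k(\tau^le^{-\tau|\xi|^2})|_{\tau=0}$. So the
series is the symbol of $(-1)^kk!\,H_k$, where the differential operators $H_a$
are the Taylor coefficients of $H$ in $\tau$. Put
$\phi_a=H_a(k-a-1)!/(k-1)!$ for $a<k$. Since
$D\tau^a=(k-1-a)\tau^{a+1}$, equation \eqref{heat} says that
$$
a(k-a)\phi_a=\sum_i\cM_i\phi_{a-1-i}\quad(a<k),\qquad
k!\,H_k=(k-1)!^2\sum_i\cM_i\phi_{k-1-i}.
$$
The first relation is the recursion for a formal solution
$r^{-k}\sum\phi_a\mu^a$ of $\cL_k\psi=0$. The last sum is the obstruction to
continuing it. This obstruction, normalized to have leading term
$(-\Delta)^k$, is $P_{2k}$ \cite{GJMS}, \cite{GZ}.
\end{proof}

Solving the recursion in this proof gives Juhl's explicit formula. Thus
\eqref{fracjuhl} extends that formula to all $\nu$.

Call a classical symbol of order $a$ universal if its term of degree $a-j$ is a
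finite sum of powers $|\xi|^{a-2i}$ multiplied by polynomials of the same kind
as the $h_{j,l}$, the same in all charts and for all metrics. The coefficients
of these polynomials may depend meromorphically on a further parameter $z$.
Compositions of operators with universal symbols have universal symbols. So do
$P_{2\nu}$ and its inverse.

For $\nu>0$, $\nu\notin\cE$, set
$$
\Lambda=|P_{2\nu}|^{1/2\nu}.
$$
Let $a(P_{2\nu})$ be the value at $z=0$ of the meromorphic continuation of the
kernel of $\Lambda^{-z}$ on the diagonal.

\begin{lemma}\label{powers}
The symbol of $\Lambda^{-z}$ is universal. In particular $a(P_{2\nu})$ is a
local invariant, polynomial in $\nu$. For a Poincar\'e metric, the value of
this polynomial at $\nu=k$ is the anomaly of the GJMS operator.
\end{lemma}

\begin{proof}
In Seeley's construction \cite{Se}, each lower order term in the symbol of
$(P_{2\nu}-\lambda)^{-1}$ is a linear combination of products
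$(p_0-\lambda)^{-i-1}q_1\cdots q_i$ with $i\geq1$. Each $q_b$ is either some
$p_j$ with $j\geq1$ or a derivative of some $p_j$ with $j\geq0$. By
\eqref{fracjuhl}, every $q_b$ contains a factor $\nu$.

The symbol of $\Lambda^{-z}$ is obtained by replacing $(p_0-\lambda)^{-i-1}$
with a constant multiple of
$$
\Big(\frac z{2\nu}\Big)_i\,|\xi|^{-z-2i\nu}.
$$
Since $\nu^i(z/2\nu)_i$ is a polynomial in $z$ and $\nu$, the symbol is
universal. Its term of degree $-z-n$ vanishes at $z=0$, and $a(P_{2\nu})$ is
$(2\pi)^{-n}$ times the integral over $|\xi|=1$ of the $z$-derivative of that
term at $0$. For a differential operator the same expression is the constant
term of the heat expansion. The last assertion now follows from
Lemma~\ref{integer}.
\end{proof}

\section{Trace Identities}\label{traces}

This section contains the proof of Theorem~\ref{global}. As in \cite{G3}, we
combine a Maass--Selberg relation with the canonical trace. The comparison of
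regularizations is in the spirit of \cite{PS}.

We need two standard facts; see \cite{KV}, \cite{Sc}. First, let $B(z)$ be a
holomorphic family of classical pseudodifferential operators of order $-z$.
Then its canonical trace $\Tr B(z)$, which is the ordinary trace when
$\operatorname{Re}z>n$, is meromorphic. Its pole at $0$ is at most simple, with
residue $\int_M\res B(0)\,dv_g$. Here $\res$ is the Wodzicki density, namely
$(2\pi)^{-n}$ times the integral over $|\xi|=1$ of the symbol of degree $-n$.
Second, if $P'$ is invertible and $P-P'$ is smoothing, then $\det P/\det P'$ is
the Fredholm determinant of $P'^{-1}P$.

Fix $\nu>0$, $\nu\notin\cE$. We write $P=P_{2\nu}$ and $S=S_\nu$, and a dot
denotes $\pa_\nu$. For large $\operatorname{Re}z$ define
$$
A(z)=\gamma(z)^{-1}S^{-1}\cP_\nu^t\,r^z\,\cP_\nu,\qquad
\gamma(z)=2^z\,\frac{\Gamma(z/2+\nu)\Gamma(z/2-\nu)}{\Gamma(\nu)\Gamma(-\nu)}.
$$
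Then $\gamma(0)=1$ and $\gamma'(0)=\kappa(\nu)$. For such $z$,
Proposition~\ref{poisson} shows that $r^{z/2}\cP_\nu:L^2(M)\to L^2(X)$ is
Hilbert--Schmidt. As $S^{-1}$ is bounded, (c) and cyclicity of the trace give
\begin{equation}\label{cyclic}
\gamma(z)\Tr A(z)=\int_Xr^z\,\Pi_\nu\,dv_+ .
\end{equation}

\begin{proposition}\label{family}
$A(z)$ continues to a meromorphic family of classical pseudodifferential
operators of order $-z$ with universal symbol. Its pole at $z=0$ is simple,
and as operators on $C^\infty(M)$,
\begin{equation}\label{MS}
A(z)=\frac2z-P^{-1}\dot P+O(z).
\end{equation}
\end{proposition}

\begin{proof}
Modulo an entire family of smoothing operators,
$$
\cP_\nu^tr^z\cP_\nu=\int_0^{r_0}r^zE^tE\,\frac{dr}r,\qquad
E^tE\in r^{-2\nu}\cS^0+\cS^{2\nu}+r^{2\nu}\cS^{4\nu}.
$$
If $F\in\cS^a$ and $\operatorname{Re}z>0$, then $\int r^zF\,dr/r$ is classical
of order $a-z$. Its homogeneous terms are obtained by integrating those of $F$
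over $(0,\infty)$. Integration by parts in $\mu$ continues it to $\C$ with
simple poles at $0,-2,-4,\ldots$. Since $2\nu\notin\Z$, this gives the
continuation of $A(z)$ and the simplicity of the pole.

A derivative of $k_l$ in $y$ or $\xi$ is $-k_{l+1}$ times the same derivative
of $|\xi|^2$. So the homogeneous terms of $E^tE$ are combinations of products
$k_lk_{l'}$, with polynomial coefficients of the same kind as the $h_{j,l}$.
Insert the definitions of $k_l$ and $k_{l'}$ and integrate first in $r$. This
gives
\[
\begin{split}
\frac{4^\nu\Gamma(\nu)}{\gamma(z)\Gamma(-\nu)}
\int_0^\infty r^zk_lk_{l'}\frac{dr}r
=\frac{\Gamma(l+\frac z2)\Gamma(l'+\frac z2)}{2\,\Gamma(l+l'+z)}
\Big(\frac z2-\nu\Big)_{l+l'}|\xi|^{2\nu-z-2l-2l'}.
\end{split}
\]
The coefficient on the right is polynomial in $\nu$. Hence $PA(z)$ has
universal symbol, and therefore so does $A(z)$.

To prove \eqref{MS}, take real $f_1,f_2\in C^\infty(M)$ and write
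$u_i=\cP_\nu f_i=r^mw^{-1}\psi_i$. Differentiating the equation for $u_1$ gives
$(\Delta_++m^2-\nu^2)\dot u_1=2\nu u_1$. By Green's formula,
$$
2\nu\int_{r>\epsilon}u_1u_2\,dv_+
=\int_M\big(\dot\psi_1\,r\pa_r\psi_2-\psi_2\,r\pa_r\dot\psi_1\big)
\Big|_{r=\epsilon}dv_g .
$$
Only the leading terms $r^{-\nu}f_i+r^\nu Sf_i$ of the two series in $\psi_i$
contribute to the coefficients of $\epsilon^0\log\epsilon$ and $\epsilon^0$ on
the right. Since $S^t=S$, these coefficients are
$-4\nu\langle Sf_1,f_2\rangle$ and $-2\nu\langle\dot Sf_1,f_2\rangle$. It
follows that
$$
\cP_\nu^tr^z\cP_\nu=\frac2zS-\dot S+O(z).
$$
Now use $\gamma(z)^{-1}=1-\kappa z+O(z^2)$ and
$P^{-1}\dot P=S^{-1}\dot S+2\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Set $C=P^{-1}\dot P-2\log\Lambda$. The terms in $\log|\xi|$ cancel, so $C$ is
classical of order $0$, and its symbol is universal by Lemma~\ref{powers}. The
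function $\eta(z)=\Tr\Lambda^{-z}=\Tr|P|^{-z/2\nu}$ is regular at $0$, and
$\log|\det P|=-2\nu\,\eta'(0)$. Differentiating under the trace for large
$\operatorname{Re}z$ and then continuing, we find
$$
\dot\eta(z)=-\frac z{2\nu}\Tr(C\Lambda^{-z}).
$$
Consequently
\begin{equation}\label{detB}
\pa_\nu\log|\det P|=-\fp_{z=0}\Tr B(z),\qquad
B(z)=\Big(\frac2z-C\Big)\Lambda^{-z},
\end{equation}
where $\fp_{z=0}$ denotes the constant term of the Laurent series.

By construction, $B(z)=2/z-P^{-1}\dot P+O(z)$. In view of \eqref{MS}, the
holomorphic family $z(A(z)-B(z))$ vanishes to second order at $z=0$. If a
holomorphic family of order $-z$ vanishes at $0$, then so does each of its
homogeneous terms, and its quotient by $z$ is again such a family. Applying
this twice, we obtain
$$
A(z)-B(z)=zY(z),
$$
with $Y(z)$ a holomorphic family of order $-z$ near $0$. Its symbol is
universal, so $\ell_\nu=\res Y(0)$ is a local invariant which is polynomial in
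$\nu$. Taking traces gives
$$
\fp_{z=0}\Tr A(z)-\fp_{z=0}\Tr B(z)=\int_M\ell_\nu\,dv_g .
$$
The pole of $\Tr A(z)$ at $0$ is simple, because the identity has no Wodzicki
residue. So by \eqref{cyclic} the first term is
$\fp(\Pi_\nu)-\kappa L(\Pi_\nu)$. Together with \eqref{detB} this proves
\eqref{detform}.

It remains to continue the determinant in $\nu$. Fix $\nu_1>0$. The homogeneous
terms of $\Lambda$ are polynomial in $\nu$. By asymptotic summation there is a
holomorphic family $\Lambda_\nu$ of first order operators with this symbol,
defined near $[0,\nu_1]$. After symmetrizing and adding a fixed smoothing
operator, we may assume that $\Lambda_\nu$ is self-adjoint and positive on
$[0,\nu_1]$. Put
$$
1+K_\nu=\Lambda_\nu^{-\nu}P_{2\nu}\Lambda_\nu^{-\nu}.
$$
By Proposition~\ref{poisson}, $K_\nu$ is a holomorphic family of smoothing
operators off $\cE$. By (c) and Cauchy's formula it is meromorphic, with poles
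of finite rank, across $\cE$. Hence
$$
\det P_{2\nu}=\exp\big(2\nu\log\det\Lambda_\nu\big)\det(1+K_\nu)
$$
is meromorphic near $[0,\nu_1]$. By (b), $P_{2\nu}$ is regular at $\nu=0$ and
$P_0^2=1$. So the value at $0$ is $\det(1+K_0)=\pm1$.
\end{proof}

\section{Ambient Expansions}\label{ambient}

In this section we determine the terms of $\Pi_\nu$ which make its renormalized
integral depend on $g$. The invariant $\at_j$ is homogeneous of degree $-2j$,
so
$$
f_j=\sigma^{2j}\at_j=r^{2j}\,\at_j|_{t=1}
$$
is a function in $r^{2j}C^\infty(\Xb)$ which depends only on $g_+$.

\begin{proposition}\label{density}
Let $\nu>0$, $\nu\notin\cE$. There are $b_\pm\in C^\infty(\Xb)$ such that
$$
\Pi_\nu=\frac2{(4\pi)^m}\sum_{j=0}^m4^{m-j}(m-j)!\,\beta'_{m-j}(\nu)\,f_j
+r^{n+2\nu}b_++r^{n-2\nu}b_-+O(r^{n+1}).
$$
\end{proposition}

We prove this by building a parametrix for $R_\nu$ from the Hadamard
coefficients of $\gt$, which are smooth across $\rho=0$ and do not involve
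$\nu$. Ambient geodesics were used to expand two-point functions in conformal
field theory by Parisini, Skenderis and Withers \cite{PSW}.

Let $\Omega(Z,Z')$ be the squared geodesic interval of $\gt$, defined near the
diagonal. In what follows $Z'$ is fixed and derivatives act on $Z$. The
Hadamard coefficients $\Ut_j(Z,Z')$ are the smooth solutions of
\begin{equation}\label{transport}
\Big(j+\tfrac12\nt\Omega\cdot\nt+\tfrac14\Dt\Omega-\tfrac{n+2}2\Big)\Ut_j
=\Dt\Ut_{j-1},
\end{equation}
with $\Ut_{-1}=0$ and $\Ut_0(Z,Z)=1$. One has $\at_j(Z)=\Ut_j(Z,Z)$. For
$j\geq1$ the operator on the left is injective on smooth functions \cite{Fr}.

The dilation field $T=t\pa_t$ satisfies $\nt T=\operatorname{Id}$ and
$|T|^2=2\rho t^2=-\sigma^2$. Set
$$
q=\Omega-|T(Z)|^2-|T(Z')|^2,\qquad
\cK=\tfrac12\nt q\cdot\nt+\tfrac14\Dt q .
$$

\begin{lemma}\label{homog}
We have $Tq=q$ and $|\nt q|^2=4|T(Z')|^2$. Also $T\Ut_j=-j\Ut_j$ and
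$\cK\Ut_j=\Dt\Ut_{j-1}$.
\end{lemma}

\begin{proof}
Let $T'$ be the parallel translate of $T(Z')$ along the geodesic from $Z'$ to
$Z$. Integrating $\nt T=\operatorname{Id}$ along this geodesic gives
$T-T'=\frac12\nt\Omega$. Hence $\Omega=|T-T'|^2$, so that
$q=-2\langle T,T'\rangle$ and $\nt q=-2T'$. The first two identities follow.

Since $\nt|T|^2=2T$ and $\Dt|T|^2=2(n+2)$, equation \eqref{transport} reads
$$
(j+T+\cK)\Ut_j=\Dt\Ut_{j-1}.
$$
Apply $T+j+1$, and use $[T,\cK]=-\cK$ and $[T,\Dt]=-2\Dt$. The functions
$V_j=(T+j)\Ut_j$ then satisfy $(j+1+T+\cK)V_j=\Dt V_{j-1}$. By injectivity and
induction they all vanish. This gives the other two identities.
\end{proof}

Now restrict to $t=t'=1$, where $q=\Omega+r^2+r'^2$. The $\rho$-lines are null
geodesics orthogonal to $TM$. So $\Omega$ and its $y$-differential vanish when
$y=y'$. On the diagonal its $y$-Hessian is $2h_r$. Thus $\Omega$ is comparable
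to $|y-y'|^2$ near the diagonal of $M$ in $\Xb\times\Xb$. In this region put
$$
c=\frac q{2rr'}=1+\frac{(r-r')^2+\Omega}{2rr'},\qquad U_j=(rr')^j\Ut_j .
$$
Then $c\geq1$, with equality only on the diagonal. There $c-1$ agrees to second
order with half the squared distance of $g_+$, and $U_j(x,x)=f_j(x)$.

For a function $u$ on $X$, \eqref{amb} gives
\begin{equation}\label{cone}
\Dt(\sigma^{-a}u)=\sigma^{-a-2}\big(\Delta_++a(n-a)\big)u .
\end{equation}
Lemma~\ref{homog} therefore translates into $|dc|^2=c^2-1$ and
\begin{equation}\label{transX}
\cK_jU_j=\big(\Delta_++(j-1)(n-j+1)\big)U_{j-1},
\end{equation}
where
$\cK_jU=\langle dc,dU\rangle+jcU+\tfrac12\big(\Delta_+c-(n+1)c\big)U$.

Next define functions $\Phi_j=\Phi_j^\nu$ of $c=\cosh\theta$ by
$$
\Phi_m=(4\pi)^{-m}\frac{e^{-\nu\theta}}{2\nu},\qquad
\Phi_{j-1}=-2\,\pa_c\Phi_j .
$$
For $j>m$ we integrate the expansion at $c=\infty$ term by term, which is
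possible because $\nu\notin\Z$. Then $\Phi_0$ is the resolvent kernel of
hyperbolic space of dimension $2m+1$. With $s=m+\nu$ we have
\begin{equation}\label{Phiform}
\Phi_j=c^{j-s}\Psi_j(c^{-2}),
\end{equation}
where $\Psi_j$ is analytic on $[0,1)$ and, if $j\geq m$, of class $C^{j-m}$ on
$[0,1]$. Moreover
\begin{equation}\label{ode}
(c^2-1)\Phi_j''+(n+1-2j)c\,\Phi_j'+\big((m-j)^2-\nu^2\big)\Phi_j=0 .
\end{equation}
This is clear for $j=m$, and differentiation takes the equation for $j$ to that
for $j-1$. No constants of integration arise for $j>m$, by \eqref{Phiform}.

\begin{proof}[Proof of Proposition~\ref{density}]
From \eqref{ode} and $|dc|^2=c^2-1$ we obtain, off the diagonal,
$$
(\Delta_++m^2-\nu^2)(U\Phi_j)
=\Phi_j\big(\Delta_++j(n-j)\big)U-\Phi_{j-1}\cK_jU .
$$
If we take $U=U_j$ and sum over $j$, the sum telescopes by \eqref{transX}.

Restrict $x'$ to a small collar. Let $\chi(x,x')$ be a smooth cutoff, equal to
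$1$ near the diagonal and supported where the $U_j$ are defined. Put
$G_\nu=\chi\sum_{j=0}^NU_j\Phi_j$. Only the term $j=0$ is singular enough to
produce a delta function. Hence
$$
(-\Delta_+-m^2+\nu^2)G_\nu=\delta_{x'}-e_\nu,
$$
where $e_\nu$ is the sum of $\chi\,r^2(rr')^N(\Dt\Ut_N)\Phi_N$ and terms
containing derivatives of $\chi$.

By \eqref{Phiform} and \eqref{key}, the terms containing derivatives of $\chi$
lie in $r^{s+2}r'^sC^\infty$. The first term is $r^{s+2}r'^s$ times a smooth
multiple of
$$
q^{N-s}\,\Psi_N(4r^2r'^2/q^2).
$$
Since $q\geq r^2+r'^2$, derivatives of order $i$ of $r^2r'^2/q^2$ in the
variables $(r^2,y,r'^2,y')$ are $O(q^{-i})$. So $e_\nu\in r^{s+2}r'^sC^{N'}$,
where $N'\to\infty$ as $N\to\infty$.

The identity $R_\nu=G_\nu+R_\nu e_\nu$ holds for $\operatorname{Re}\nu>0$. If
$N$ is large, it continues by (a) to any given disc about $0$, with $\cE$
removed. By (a) and Sobolev embedding, the kernel of $R_\nu e_\nu$ is in
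$(rr')^sC^{N''}$, where $N''\to\infty$ as $N\to\infty$.

Subtract the identities for $\nu$ and $-\nu$ and restrict to the diagonal.
After Taylor expansion, the remainders give
$r^{n+2\nu}b_++r^{n-2\nu}b_-+O(r^{n+1})$. The terms with $j>m$ are
$O(r^{n+2})$. For the others, note that
$$
2\nu\big(\Phi_m^\nu-\Phi_m^{-\nu}\big)=\frac{2\cosh\nu\theta}{(4\pi)^m}
=\frac2{(4\pi)^m}\,{}_2F_1\Big(\nu,-\nu;\frac12;\frac{1-c}2\Big).
$$
Applying $(-2\pa_c)^l$ to the hypergeometric function at $c=1$ gives
$$
\frac{(\nu)_l(-\nu)_l}{(1/2)_l}=4^l\,l!\,\beta_l'(\nu).
$$
Taking $l=m-j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{klein}]
Let $R^0_\nu$ be the resolvent of hyperbolic space. The formula of Patterson
and Perry \cite{PP} states that, outside a discrete set,
$$
\frac{\cZ'}{\cZ}(m+\nu)=2\nu\,\fp\big((R_\nu-R^0_\nu)(x,x)\big).
$$
Put $b(\nu)=2\,m!\,\pi^{-m}\beta_m'(\nu)$. The calculation just made shows that
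$2\nu(R^0_\nu-R^0_{-\nu})(x,x)=b(\nu)$. As $\gt$ is flat,
Proposition~\ref{density} gives $L(\Pi_\nu)=b(\nu)L(1)$. So \eqref{detform}
becomes
$$
\pa_\nu\log\det P_{2\nu}=\pa_\nu\log\frac{\cZ(m-\nu)}{\cZ(m+\nu)}
-b(\nu)V+\kappa(\nu)b(\nu)L(1)+\int_M\ell_\nu\,dv_g .
$$
The poles of $\kappa$ in $[0,m)$ are cancelled by zeros of $b$, and $L(1)$ is
the integral of a local invariant. Both the determinant and the quotient of
zeta functions are meromorphic and equal $\pm1$ at $\nu=0$. Integration up to
$\nu=k$ gives the result.
\end{proof}

\section{Anomaly Formulae}\label{anomalies}

We now prove Theorems~\ref{anomaly} and \ref{polyakov}. Throughout this section
$g_+$ is a Poincar\'e metric and $n\geq4$. A prime denotes
$\pa_\epsilon|_{\epsilon=0}$ along the family $e^{2\epsilon\omega}g$, with
$g_+$ and the point of $X$ held fixed. The function $(\log r)'$ is smooth on
$\Xb$ and equals $\omega$ on $M$. For $f$ independent of $g$, the definitions
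give
\begin{equation}\label{vary}
L(f)'=0,\qquad \fp(f)'=L\big((\log r)'f\big).
\end{equation}

The next lemma computes this variation for the $f_j$. Its first assertion goes
back to \cite{CQY}. The reduction used for the second is the one applied to
even-dimensional $X$ in \cite{CKLTY}.

\begin{lemma}\label{gradients}
For $1\leq j\leq m$,
$$
\grad V\equiv\frac{2(-1)^m}{4^m\,m!\,(m-1)!}\,Q,\qquad
\grad\fp(f_j)\equiv\frac{(j-1)!}{4^{m-j}(m-j)!\,(m-1)!}\,I_j .
$$
\end{lemma}

\begin{proof}
Denote the coefficient of $Q$ by $\alpha$. By \cite[Theorem 3.1]{FG1} there is
an even polynomial $u_0$ in $r$ of degree at most $n-2$, without constant term
and with coefficients natural in $g$, such that $u=\log r+u_0$ satisfies
$$
\Delta_+u+n=n\alpha\,Q\,r^n+O(r^{n+2}).
$$
The function $u'$ is smooth and equals $\omega$ on $M$. The flux of
$u'\nabla u$ through a level set of $r$ has no logarithmic term, so
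$L(u'\Delta_+u)=-L(\langle du',du\rangle)$. Hence
$$
nL(u')=L\big(u'(\Delta_+u+n)\big)+L\big(\langle du',du\rangle\big)
=n\alpha\int_M\omega Q\,dv_g+\tfrac12L\big(|du|^2\big)' .
$$
By \eqref{vary}, $V'=L(u')-L(u_0)'$. Both $L(u_0)$ and $L(|du|^2)$ are
integrals of local invariants. This proves the first assertion.

For $j\leq i\leq m$ put $\varphi_i=\sigma^{2i}\Dt^{i-j}\at_j$. These are
functions on $X$ independent of $g$, and $\varphi_j=f_j$. By \eqref{cone},
$$
\varphi_{i+1}=\big(\Delta_++4i(m-i)\big)\varphi_i .
$$
By the divergence theorem, $-\fp(\Delta_+\varphi_i)$ is the integral over $M$
of the coefficient of $r^n$ in $w^2r\pa_r\varphi_i$. That coefficient is a
local invariant. Therefore
$$
\grad\fp(\varphi_m)\equiv\prod_{i=j}^{m-1}4i(m-i)\cdot\grad\fp(f_j).
$$
Finally $\varphi_m=r^nI_j+O(r^{n+2})$. This shows that $I_j$ is conformally
invariant of weight $-n$, and by \eqref{vary} that $\grad\fp(\varphi_m)=I_j$.
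\end{proof}

We also need the usual variation formula for the determinant \cite{Br1}. By
conformal covariance, $\widehat P_{2\nu}$ is conjugate to
$e^{-\nu\omega}P_{2\nu}e^{-\nu\omega}$. So the variation of $\zeta(z)$ is
$2\nu z\Tr(\omega|P_{2\nu}|^{-z})$, with the kernel of $P_{2\nu}$ omitted. It
follows that
\begin{equation}\label{vardet}
\grad\log|{\det}'P_{2\nu}|=-2\nu\Big(a(P_{2\nu})-\sum_i\phi_i^2\Big).
\end{equation}
This applies to the GJMS operators, and also to all $\nu>0$ outside $\cE$, for
which the sum is empty.

\begin{proof}[Proof of Theorem~\ref{anomaly}]
The assertion is local, so we may replace $M$ by two copies of itself. These
bound $\Xb=M\times[0,1]$, which carries a Poincar\'e metric with the given
boundary metric.

Let $\nu>0$, $\nu\notin\cE$. Since $2\nu\notin\Z$, the last three terms in
Proposition~\ref{density} contribute nothing to \eqref{vary}. Applying
Lemma~\ref{gradients} to the others and comparing with \eqref{cW}, we obtain
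$$
\grad\fp(\Pi_\nu)=2\,\pa_\nu(c_\nu Q+\cW_\nu)+\grad\int_MJ_\nu\,dv_g,
$$
where $J_\nu$ is a local invariant, polynomial in $\nu$.

Now take the gradient of \eqref{detform}. The term $L(\Pi_\nu)$ does not vary.
On the left the gradient commutes with $\pa_\nu$, as one sees by integrating
\eqref{vardet} along $e^{2\epsilon\omega}g$ and using Lemma~\ref{powers}. The
result is
$$
\pa_\nu\big(\nu\,a(P_{2\nu})\big)=\pa_\nu(c_\nu Q+\cW_\nu)
+\tfrac12\grad\int_M(J_\nu-\ell_\nu)\,dv_g .
$$
Both sides are polynomials in $\nu$, so the identity holds for every $\nu$. The
polynomials $\nu\,a(P_{2\nu})$, $c_\nu$ and $\cW_\nu$ vanish at $\nu=0$.
Integrating from $0$ to $k$ and using the last part of Lemma~\ref{powers} gives
\eqref{anomform}, with
$$
F_k=\frac12\int_0^k(J_\nu-\ell_\nu)\,d\nu .
$$
The gradient term has integral zero, because $\int F_k\,dv_g$ is invariant
under constant rescaling.
\end{proof}

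\begin{proof}[Proof of Theorem~\ref{polyakov}]
Substitute \eqref{anomform} into \eqref{vardet} and integrate along
$e^{2\epsilon\omega}g$, $0\leq\epsilon\leq1$. On this path the number of
negative eigenvalues is constant, and so is $\cW_k\,dv$. The density $Q\,dv$
equals $(Q+\epsilon P_n\omega)\,dv_g$. This accounts for the first three terms.

The functions $e^{(k-m)\epsilon\omega}\phi_i$ form a basis of the kernel, with
Gram matrix $\int e^{2k\epsilon\omega}\phi_i\phi_j\,dv_g$. The logarithmic
derivative of its determinant is the contribution of the sum in
\eqref{vardet}. This gives the last term.
\end{proof}

\end{document}
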